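\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\renewcommand{\L}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\Rh}{\widehat{\R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\dimA}{\dim_{\mathrm A}}
\newcommand{\dimH}{\dim_{\mathrm H}}

\title{Rigidity of Geodesic Planes Without Thick Recurrence}
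\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a rigidity theorem for geodesic planes in every geometrically finite hyperbolic $3$-manifold with Zariski dense fundamental group $\G$. If a circle $C$ meets the limit set $\L$, then either $\G C$ is dense among all such circles, or $C\cap\L$ coincides with the limit set of the stabilizer of $C$ up to a set of Hausdorff dimension zero. Nothing is assumed about the topology of the manifold, its cusps, or the recurrence of horocycles. When $\L$ is connected and the stabilizer is finitely generated, we obtain a necessary and sufficient condition for density. We also give a negative answer to a question of McMullen, Mohammadi and Oh on planes in quasifuchsian manifolds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation of Results}

Let $M$ be a complete hyperbolic $3$-manifold. If $M$ has finite volume, every geodesic plane in $M$ is closed or dense, by theorems of Ratner~\cite{Ratner} and Shah~\cite{Shah}. McMullen, Mohammadi and Oh~\cite{MMO1,MMO2} proved the same dichotomy in the interior $M^*$ of the convex core when $M$ is convex cocompact and acylindrical. Benoist and Oh~\cite{BO} extended it to geometrically finite manifolds with acylindrical compact core.

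In these works the topological hypothesis forces certain horocycles to return to a compact set at \emph{every} scale, a property called $K$-thick recurrence. Khalil~\cite{Khalil} showed that this property fails for generic frames as soon as $M$ has a rank-$1$ cusp, and gave two sufficient conditions for density when the limit set is a circle packing. For a general geometrically finite manifold, the strongest earlier result on individual planes that we know is~\cite[Theorem 1.8]{BO}. It keeps thickness as a hypothesis: the boundary circle of the plane must contain a uniformly perfect set of limit points. Results on generic orbits can be found in~\cite{MO,MS}.

In this article we remove thickness from the problem. Theorem~\ref{main} says that, in any Zariski dense geometrically finite manifold, a positive dimensional set of limit points on the boundary of a plane either comes from the fundamental group of the plane or forces the plane to be dense. Theorem~\ref{general} is a version for arbitrary Kleinian groups. For connected limit sets we prove a converse, which gives an exact density criterion, Theorem~\ref{criterion}. Finally, Theorem~\ref{example} shows that the closed-or-dense dichotomy itself is false in this generality, even for circles rich in limit points. This answers the question posed at the end of~\cite[\S1]{MMO2}.

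\subsection{Preliminary Notions}

Let $G=\mathrm{PSL}_2(\C)$ and $H=\mathrm{PSL}_2(\R)$. A Kleinian group is a discrete subgroup $\G<G$. We write $M=\G\backslash\H^3$, and $\L=\L(\G)$ for the limit set. The group is Zariski dense (in $G$ as a real group) exactly when $\L$ is not contained in a circle.

The space of oriented circles is $\mc C=G/H$, and $\mc C_\L$ is the closed subset of circles meeting $\L$. A circle $C$ bounds a plane $\hull(C)\subset\H^3$, which projects to a geodesic plane $P\subset M$. The stabilizer $\G^C$ of $C$ in $\G$ is the fundamental group of $P$, and $\L(\G^C)\subset C\cap\L$. We say that $\G C$ is \textbf{dense} if $\overline{\G C}=\mc C_\L$. This implies that $P$ is dense in $M$. The circle $C$ \textbf{separates} $\L$ if there are limit points on both sides of it.

The \textbf{Assouad dimension} $\dimA F$ of a compact set $F$ is the infimum of those $\alpha$ for which the intersection of $F$ with any ball of radius $R$ can be covered by $O((R/r)^\alpha)$ balls of radius $r$, uniformly in $0<r<R$. It is at least the upper box dimension, and hence at least the Hausdorff dimension $\dimH F$.

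\subsection{Rigidity of Non-dense Planes}

Our main result is the following.

\begin{theorem}\label{main}
Let $\G$ be a Zariski dense geometrically finite Kleinian group and let $C\in\mc C_\L$. If $\G C$ is not dense, then every compact subset of $(C\cap\L)\setminus\L(\G^C)$ has Assouad dimension zero. In particular,
\[ \dimH\big((C\cap\L)\setminus\L(\G^C)\big)=0. \]
\end{theorem}

The theorem applies to quasifuchsian groups, to manifolds with compressible boundary, and to circle packing groups with rank-$1$ cusps. For circle packings and \emph{closed} orbits, Khalil~\cite[Theorem 1.4]{Khalil} showed that $C\cap\L$ and $\L(\G^C)$ differ only by isolated points. Theorem~\ref{main} makes a comparison of this kind for every orbit which is not dense.

\begin{corollary}\label{cor}
Let $\G$ be as in Theorem~\ref{main} and suppose that $\dimH(C\cap\L)>0$.
\begin{enumerate}
\item If $\G^C$ is elementary, as it is for all but countably many circles, then $\G C$ is dense.
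\item If $C$ separates $\L$, then $\G C$ is discrete or dense.
\item If a finite index subgroup of $\G$ lies in $\mathrm{PSL}_2(\Z[i])$, as for the Apollonian group, then $\G C$ is closed or dense.
\end{enumerate}
\end{corollary}

Part (2) extends~\cite[Theorem 1.8]{BO} from uniformly perfect sets to all sets of positive dimension.

\begin{remark}
One cannot pass from positive dimension to uniform perfectness by taking limits. The set of numbers in $[0,1]$ whose binary digits vanish outside the squarefree positions has dimension $6/\pi^2$. Gaps of any given length between squarefree numbers recur periodically, so no limit of rescalings of this set contains a uniformly perfect set.
\end{remark}

Geometric finiteness is used only to control excursions out of compact sets. Let $\L_{\mathrm b}$ be the set of endpoints of geodesic rays whose projection to $M$ is bounded.

\begin{theorem}\label{general}
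Let $\G$ be any Zariski dense Kleinian group, possibly infinitely generated, and let $C\in\mc C_\L$. If $\G C$ is not dense, then $\dimH\big((C\cap\L_{\mathrm b})\setminus\L(\G^C)\big)=0$.
\end{theorem}

\subsection{An Exact Density Criterion}

Suppose that $\L$ is connected, as it is for circle packings and quasifuchsian groups. Then density can be read off from the set $C\cap\L$.

\begin{theorem}\label{criterion}
Let $\G$ be a Zariski dense geometrically finite Kleinian group with connected limit set, and let $\delta=\dimH\L$. For $C\in\mc C_\L$ with $\G^C$ finitely generated, the following are equivalent.
\begin{enumerate}
\item $\G C$ is dense.
\item Some compact subset of $(C\cap\L)\setminus\L(\G^C)$ has positive Assouad dimension.
\item Some compact subset of $(C\cap\L)\setminus\L(\G^C)$ has Assouad dimension at least $\delta-1$.
\end{enumerate}
In particular, a circle with trivial stabilizer has a dense orbit if and only if $\dimA(C\cap\L)>0$.
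\end{theorem}

\subsection{Planes in Quasifuchsian Manifolds}

The planes with wild closures in~\cite[Appendix A]{MMO1} lie in quasifuchsian manifolds and satisfy $|C\cap\L|=2$. McMullen, Mohammadi and Oh~\cite[\S1]{MMO2} asked whether, in a quasifuchsian manifold, $|C\cap\L|>2$ implies that $P\cap M^*$ is closed or dense in $M^*$. By Theorem~\ref{main}, it is dense whenever $\dimH(C\cap\L)>\dimH\L(\G^C)$. In general the answer is no.

\begin{theorem}\label{example}
There is a quasifuchsian manifold containing a plane $P$ with $|C\cap\L|=4$ for which $P\cap M^*$ is neither closed nor dense in $M^*$. There is also such an example in which $C\cap\L$ contains a uniformly perfect Cantor set.
\end{theorem}

We do not classify the closures of the planes which Theorem~\ref{main} leaves over. In particular, we do not decide whether \emph{every} plane meeting the interior of the convex core of the Apollonian orbifold is closed or dense; see~\cite{Zhang} for that question.

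\subsection{Recurrence at Most Scales}

The arguments of~\cite{MMO1,MMO2,BO} use minimal sets, following Margulis~\cite{Margulis}. We use a stationary measure. Zooming into a set of positive dimension, in the manner of Furstenberg's CP-processes~\cite{Furstenberg}, produces a Markov chain of positive entropy on the orbit closure. Along its paths, horocycles recur at most scales, though not at all of them.

We then apply polynomial shearing at the available scales. The idea of finding usable times by sliding along the geodesic flow comes from Lindenstrauss's low entropy method~\cite{Lindenstrauss}. Two features are particular to our setting. First, the object we shear is a closed set depending semicontinuously on the frame, so only one of the two diverging orbits has to be recurrent. Second, sliding does not help when the divergence is a time change, and there we use entropy to select pairs of orbits which separate at a usable scale. Rank-$1$ cusps are handled by showing that a non-dense circle has essentially no entropy inside them.

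Section~\ref{prelims} fixes notation and states the technical form of the main result, Theorem~\ref{technical}, which is proved in Sections~\ref{process}--\ref{density}. Section~\ref{cusps} treats the cusps and proves Theorem~\ref{main} and Corollary~\ref{cor}. Theorems~\ref{criterion} and~\ref{example} are proved in Sections~\ref{converse} and~\ref{examples}.

\section{Background and Preliminaries}\label{prelims}

\subsection{Frames and Circles}

We regard elements of $G$ as M\"obius maps, use the model $\H^3=\C\times\R_{>0}$, and put $o=(0,1)$. A frame is a point $x=\G g$ of $\G\backslash G$. The limit set seen from $x$ is $\L_x=g^{-1}\L$.

Fix a circle $C=g_*\Rh\in\mc C_\L$ and put
\[ x_*=\G g_*,\qquad X=\overline{x_*H}. \]
Thus $\G g\in X$ if and only if $g\Rh\in\overline{\G C}$. Density will always be deduced from the following result.

\begin{proposition}[{\cite[Corollary 4.2]{MMO1}; see also \cite[Proposition 3.1]{BO}}]\label{sweep}
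Let $\G$ be a Zariski dense Kleinian group. If the union of a family of circles contains a non-empty open subset of $\L$, then some member of the family has a dense orbit.
\end{proposition}

For an interval $J\subset\R$ with left endpoint $t$ and length $r=|J|$, and for $\tau\in\R$, let
\[ \phi_J(z)=t+rz,\qquad v_\tau(z)=z+i\tau. \]
Note that $\phi_J\in H$. To each $x\in X$ we attach the closed set
\[ S(x)=\{\tau\in\R: xv_\tau\in X\}, \]
which contains $0$. It records the horizontal lines, seen from $x$, which belong to $\overline{\G C}$. Since $\phi_Jv_\tau=v_{r\tau}\phi_J$, we have
\begin{equation}\label{scaling}
S(x\phi_J)=|J|^{-1}S(x).
\end{equation}
We give the closed subsets of $\R$ the Chabauty topology, which is compact and metrizable. As $X$ is closed, $S$ is upper semicontinuous: if $x_k\to x$, $\tau_k\in S(x_k)$ and $\tau_k\to\tau$, then $\tau\in S(x)$. In particular $S$ is Borel.

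\subsection{Coordinates Near the Identity}

An element $f\in G$ near the identity $e$ will be written as
\begin{equation}\label{coords}
f(z)=\beta+\frac{\lambda z}{1+cz},
\end{equation}
with $(\beta,\lambda,c)\in\C^3$ near $(0,1,0)$. Its deviation from $H$ is measured by the real polynomial of degree at most $2$
\begin{equation}\label{Q}
Q(t)=|1+ct|^2\Im f(t)=|1+ct|^2\Im\beta+t\Im\lambda+t^2\Im(\lambda\bar c),\qquad t\in\R.
\end{equation}
Suppose that $x=x'f$. Let $J$ be an interval with left endpoint $t$ and length $r$, and let $J'$ be the interval with left endpoint $\Re f(t)$ and the same length. A direct computation gives
\begin{equation}\label{shear}
x\phi_J=x'\phi_{J'}\ell,\qquad
\ell(z)=\phi_{J'}^{-1}f\phi_J(z)=\frac{iQ(t)}{r|1+ct|^2}+\frac{\lambda z}{(1+ct)(1+ct+crz)}.
\end{equation}

\subsection{Tight Sets}

For an integer $b\ge2$, a $b$-adic interval is one of the form $[jb^{-n},(j+1)b^{-n})\subset[0,1)$. It has $b$ children.

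\begin{definition}
A compact set $F\subset[0,1)$ is \textbf{tight} if for every $b\geq 2$ there is a compact set $K_b\subset\G\backslash G$ such that each $b$-adic interval $J$ with $x_*\phi_J\notin K_b$ has at most six children meeting $F$.
\end{definition}

\begin{theorem}\label{technical}
Let $\G$ be a Zariski dense Kleinian group. Suppose that $F$ is tight, $\dimA F>0$, and $g_*F\subset\L\setminus\L(\G^C)$. Then $\G C$ is dense.
\end{theorem}

The normalization $F\subset[0,1)$ is harmless. Assouad dimension is invariant under bi-Lipschitz maps, and that of a finite union is the largest of the dimensions of the pieces. So a compact subset of $C$ of positive Assouad dimension has positive Assouad dimension within some half of $C$, and we may choose $g_*$ to map $[0,1/2]$ onto that half.

\section{A Stationary Process of Frames}\label{process}

In this section and the next two, we assume the hypotheses of Theorem~\ref{technical}. Fix an integer $b$ with $\log8/\log b<\dimA F$. For a digit $d\in\{0,\dots,b-1\}$, put $\phi_d(z)=(z+d)/b$.

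\subsection{Construction of the Process}

Let $\mc K$ be the compact space of non-empty closed subsets of $\Rh$. The group $H$ acts on the locally compact space $Y=X\times\mc K$ by $(x,E)h=(xh,h^{-1}E)$. Put $y_*=(x_*,F)$. Let $Y_0$ be the closed set of all limits of sequences $y_*\phi_{J_k}$, where the $J_k$ are $b$-adic intervals meeting $F$ and $|J_k|\to0$. Every $(x,E)\in Y_0$ satisfies
\begin{equation}\label{Y0}
E\subset\L_x,\qquad E\cap[0,1]\neq\emptyset.
\end{equation}

\begin{proposition}
There are Borel functions $p_0,\dots,p_{b-1}:Y\to[0,1]$ with sum $1$ such that the Markov chain which moves from $y$ to $y\phi_d$ with probability $p_d(y)$ has an ergodic stationary probability measure $\mu$ with
\[ \mu(Y_0)=1,\qquad \mathsf h:=-\int\sum_d p_d\log p_d\,d\mu>0. \]
\end{proposition}

\begin{proof}
For infinitely many $N$, some $b$-adic interval $I_0$ has at least $8^N$ descendants of generation $N$ meeting $F$. Otherwise we would have $\dimA F\le\log8/\log b$. Choose one of these descendants uniformly at random. This gives random intervals $I_0\supset\dots\supset I_N$ and digits $d_n$ with $\phi_{I_{n+1}}=\phi_{I_n}\phi_{d_n}$. Define measures on $Y$ by
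\[ \mu_N^d=\frac1N\sum_{n<N}\mathbb E\big[\mathbf 1_{\{d_n=d\}}\,\delta_{y_*\phi_{I_n}}\big]. \]

Let $\mathsf h(I_n)$ be the entropy of the law of $d_n$ given $I_n$. It is at most $\log b$, and by the chain rule its average over $n$ and $I_n$ is at least $\log8$. Hence $\mathsf h(I_n)>\log7$ with probability bounded below independently of $N$, when $n<N$ is chosen uniformly. In that event $x_*\phi_{I_n}\in K_b$ by tightness, and two digits have conditional probabilities bounded below in terms of $b$. Along a subsequence there are therefore digits $d\ne d'$ such that $\mu^d_N$ and $\mu_N^{d'}$ dominate a common measure of definite mass on the compact set $K_b\times\mc K$.

Pass to vague limits $\mu^d$ and put $\mu=\sum_d\mu^d$. Two of the $\mu^d$ dominate a common non-zero measure. Since $|I_n|\le b^{-n}$, the measure $\mu$ is carried by $Y_0$. Each $\phi_d$ acts on $Y$ as a homeomorphism, and the measures $\sum_d(\phi_d)_*\mu_N^d$ and $\sum_d\mu^d_N$ differ by at most $2/N$ in total variation. So $\sum_d(\phi_d)_*\mu^d=\mu$.

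Let $p_d=d\mu^d/d\mu$. Then $\mu$ is stationary, and $\mathsf h>0$ because two of the $p_d$ are simultaneously positive on a set of positive measure. Finally, normalize $\mu$ and replace it by an ergodic component which is carried by $Y_0$ and has $\mathsf h>0$.
\end{proof}

Let $\omega=(y_n,d_n)_{n\in\Z}$ be the corresponding stationary ergodic process, where $y_n=(x_n,E_n)$ and $y_{n+1}=y_n\phi_{d_n}$. We call $\omega$ a \textbf{path}. By~\eqref{scaling} and the ergodic theorem, almost surely
\begin{equation}\label{birkhoff}
S(x_n)=b^nS(x_0),\qquad -\frac1N\log\prod_{0\le n<N}p_{d_n}(y_n)\longrightarrow\mathsf h.
\end{equation}
Let $\nu_y$ be the law of the point $\eta=\sum_{n\ge0}d_nb^{-n-1}\in[0,1]$ for the chain started at $y$.

\begin{lemma}\label{nu}
For $\mu$-almost every $y=(x,E)$, the measure $\nu_y$ has no atoms and is carried by $E$.
\end{lemma}

\begin{proof}
By~\eqref{birkhoff}, the digit sequence which occurs almost surely has conditional probability zero given $y_0$. A real number has at most two expansions, so there are no atoms. Applying~\eqref{Y0} to $y_n$ shows that $E_0$ comes within $b^{-n}$ of $\eta$ for every $n$.
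\end{proof}

\subsection{Good Levels}\label{good}

Fix $0<\e<1/20$ so small that
\begin{equation}\label{eps}
\mathsf H(\e)+\e\log(4b^2)<\mathsf h/2,
\end{equation}
where $\mathsf H(\e)=-\e\log\e-(1-\e)\log(1-\e)$. Let $K\subset Y$ be any compact set with $\mu(K)>1-\e/5$; we shall specify it when needed. Write $\mathsf P^n(y,\cdot)$ for the law of the chain $n$ steps after $y$. Given $\rho>0$, an integer $m\ge0$ is a \textbf{good level} of a path if
\begin{enumerate}
\item[(G1)] $\mathsf P^n(y_{-m-n},K)\ge1/2$ for all $n\ge0$;
\item[(G2)] $\nu_{y_{-m}}$ gives mass at most $1/10$ to every closed interval of length $2\rho$.
\end{enumerate}
Other levels are \textbf{bad}.

The sequence $\mathsf P^n(y_{-m-n},Y\setminus K)$, $n\ge 0$, is a reversed martingale with mean less than $\e/5$. By Doob's inequality, (G1) fails with probability less than $2\e/5$. By Lemma~\ref{nu}, we can fix $\rho$ so that (G2) fails with probability less than $\e/10$. A given level is then bad with probability less than $\e/2$.

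Call a path \textbf{regular} if, for every $N\ge1$, at most $\e N$ levels in $[0,N)$ are bad. By the maximal ergodic theorem, regular paths have probability at least $1/2$. For a regular path the level $0$ is good, so $y_0\in K$.

The next lemma is our substitute for thick recurrence. For $Q=q_0+q_1t+q_2t^2$ and real $m$, put
\[ \|Q\|_m=\max\{|q_0|,\ |q_1|b^m,\ |q_2|b^{2m}\}. \]

\begin{lemma}\label{returns}
Let $s<m$ be good levels of a path, with $b^{s-m}\le\rho/2$, and let $Q$ be a real polynomial of degree at most $2$. There is an interval $J$ of length $b^s$ such that $y_0\phi_J\in K$, and whose left endpoint $t$ satisfies
\[ \tfrac12\rho b^m\le|t|\le b^m,\qquad (1+4/\rho)^{-2}\|Q\|_m\le|Q(t)|\le3\|Q\|_m. \]
\end{lemma}

\begin{proof}
We have $y_{-m}=y_0\phi_I$ for a closed interval $I\supset[0,1]$ of length $b^m$. Run a new copy of the chain from $y_{-m}$. After $m-s$ steps it is at $y_0\phi_J$, where $J\subset I$ is a closed interval of length $b^s$ containing $\phi_I(\eta)$. By (G1) at level $s$, this state is in $K$ with probability at least $1/2$.

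Let $Z\subset\C$ consist of $0$ and, if $Q\neq0$, the roots of $Q$. By (G2) at level $m$, the distance from $\phi_I(\eta)$ to $Z$ is at least $\rho b^m$ with probability at least $7/10$. Choose an outcome in both events. Then $|t|\le b^m$ and $|t-\zeta|\ge\rho b^m/2$ for $\zeta\in Z$, so $b^m+|\zeta|\le(1+4/\rho)|t-\zeta|$. The lower bound for $|Q(t)|$ follows by factoring $Q$, and the upper bound is clear.
\end{proof}

\subsection{Pairs Which Separate at a Good Level}

If $x=x'f$ with $f$ as in~\eqref{coords}, then the geodesics obtained by zooming out from $x$ and $x'$ separate at scale $1/|c|$. We now use entropy to make this scale good.

\begin{lemma}\label{pairs}
Let $j\ge3$ be an integer. Every neighborhood of $e$ in $G$ contains an element $f$ for which there are a regular path, a good level $m$ of that path, and a frame $x'\in X$ such that
\[ x_0=x'f,\qquad S(x')=S(x_0),\qquad \tfrac12b^{-j-1}\le|c|\,b^m\le2b^{-j}. \]
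\end{lemma}

\begin{proof}
Let $B$ be a neighborhood of $e$, as small as we please. There is a frame $x^\circ$ such that the regular paths with $x_0\in x^\circ B$ have probability $p>0$. Choose a compact set $K'\subset X$ which contains $x_{-N}$ with probability greater than $1-p/3$; by stationarity it can be taken independent of $N$. By~\eqref{birkhoff} and stationarity, for large $N$ we have $\prod_{-N\le n<0}p_{d_n}(y_n)\le e^{-\mathsf hN/2}$ with probability greater than $1-p/3$.

Condition on $y_{-N}$. We find a state $(\hat x,\hat E)$ with $\hat x\in K'$, and at least $(p/3)e^{\mathsf hN/2}$ regular paths which are at that state at time $-N$, have $x_0\in x^\circ B$, and have distinct words $(d_{-N},\dots,d_{-1})$. There are at most $e^{\mathsf H(\e)N}$ possibilities for the set of bad levels in $[0,N)$. We may thus keep
\begin{equation}\label{many}
\text{at least }(p/3)\,e^{(\mathsf h/2-\mathsf H(\e))N}\text{ paths}
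\end{equation}
for which this set is the same. Their frames at time $0$ have the form
\[ x^\circ g_i=\hat x\phi_{J_i},\qquad g_i\in B, \]
where the $J_i$ are distinct $b$-adic intervals of length $b^{-N}$, with left endpoints $t_i$. By~\eqref{scaling}, $S$ takes the same value $b^NS(\hat x)$ at all of these frames.

Put $w_i=1/g_i(\infty)$, a point near $0$. For a pair $(i,i')$, let $f=g_{i'}^{-1}g_i$, with coordinates $(\beta,\lambda,c)$. Since $-1/c=f^{-1}(\infty)=g_i^{-1}(1/w_{i'})$ and $B$ is small,
\begin{equation}\label{cw}
\tfrac12|w_i-w_{i'}|\le|c|\le2|w_i-w_{i'}|.
\end{equation}

We claim that a set of diameter at most $b^{-N}$ contains $w_i$ for at most $O_{K'}(1)$ indices $i$. Indeed, the element
\[ \gamma=\phi_{J_{i'}}f\phi_{J_i}^{-1}:\quad z\mapsto t_{i'}+b^{-N}\beta+\frac{\lambda(z-t_i)}{1+cb^N(z-t_i)} \]
satisfies $\hat x\gamma=\hat x$. If $|c|\le2b^{-N}$, then $\gamma$ lies in a fixed compact subset of $G$, which leaves $O_{K'}(1)$ possibilities. Given $i$, the element $\gamma$ determines $i'$, because $|\gamma(t_i)-t_{i'}|<b^{-N}/2$. This proves the claim.

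Suppose that there is no good level $m<N$ for which some pair satisfies
\begin{equation}\label{window}
b^{-m-j-1}<|w_i-w_{i'}|\le b^{-m-j}.
\end{equation}
Let $A_m$ be the least number of sets of diameter at most $b^{-m-j}$ needed to cover $\{w_i\}$. Then $A_0=1$, as $B$ is small. We always have $A_{m+1}\le4b^2A_m$, and by our supposition $A_{m+1}=A_m$ when $m$ is good. Hence $A_N\le(4b^2)^{\e N}$. By the claim and~\eqref{eps}, this contradicts~\eqref{many} for large $N$.

So~\eqref{window} holds for some pair and some good level. By~\eqref{cw}, the path with index $i$ and the frame $x'=x^\circ g_{i'}$ are as required.
\end{proof}

\section{Shearing at Good Levels}\label{shearing}

The goal of this section is to show that $S(x_0)$ is almost surely a cone. The first two lemmas concern the following data: regular paths $\omega_k$, frames $x_k'\in X$, and elements $f_k\to e$ with
\[ x_0(\omega_k)=x_k'f_k. \]
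Let $(\beta_k,\lambda_k,c_k)$ and $Q_k$ be attached to $f_k$ by~\eqref{coords} and~\eqref{Q}, and put
\[ n_k=\sup\{m\in\R:\|Q_k\|_m\le1\}. \]
Then $n_k\to\infty$, and for large $k$ we have $n_k=\infty$ exactly when $Q_k$ is constant.

We say that the data \textbf{produce} $\ell\in G$ at $(\bar x,\bar E)\in K$ if, along a subsequence, there are intervals $J_k,J_k'$ with $|J_k|=|J_k'|$ such that
\[ y_0(\omega_k)\phi_{J_k}\in K,\qquad y_0(\omega_k)\phi_{J_k}\to(\bar x,\bar E),\qquad x'_k\phi_{J'_k}\to\bar x\ell^{-1}. \]
In that case $\bar x\ell^{-1}\in X$. We drop the index $k$ in the proofs and pass to subsequences freely.

\begin{lemma}\label{translation}
Suppose that $n_k<\infty$ and $|c_k|b^{6n_k/5}\to0$. Then the data produce $v_\tau$, for some $\tau\ne0$, at a point of $K$. Moreover, along a subsequence, $\tau$ has the sign of $Q_k(t_k)$ for some real $t_k$ with $|t_k|\to\infty$.
\end{lemma}

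\begin{proof}
For an integer $m\in[n,6n/5]$, put $s(m)=\lfloor\log_b\|Q\|_m\rfloor$. In this range $\|Q\|_m\ge1>|q_0|$, so $b\|Q\|_m\le\|Q\|_{m+1}$. Thus $s(m)$ is strictly increasing, and $0\le s(m)\le2(m-n)\le2n/5$. There are at least $n/5-1$ values of $m$, and at most $\e(6n/5+1)$ bad levels in $[0,6n/5]$. Since $\e<1/20$, for large $k$ we can choose $m$ so that both $m$ and $s=s(m)$ are good.

As $m-s\ge3n/5\to\infty$, Lemma~\ref{returns} applies. It gives an interval $J$ of length $r=b^s$ with $y_0\phi_J\in K$, for which $|t|\to\infty$ and $|Q(t)|/r$ stays between two positive constants. Also $ct\to0$ and $cr\to0$, since $|t|,r\le b^{6n/5}$. By~\eqref{shear}, $\ell\to v_\tau$ with $\tau=\lim Q(t)/r\ne0$.
\end{proof}

\begin{lemma}\label{dilation}
Suppose that $m_k$ is a good level of $\omega_k$, that $m_k\le5n_k/4$, and that $|c_k|b^{m_k}\to\kappa\in(0,1/4]$. Then the data produce, at a point of $K$, a dilation $z\mapsto\theta z$ with $\theta>0$ and $0<|\log\theta|\le3\kappa$.
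\end{lemma}

\begin{proof}
Since $c\to0$, we have $m\to\infty$. Since $m-n\le m/5$, we have $\|Q\|_m\le b^{2m/5}$. By regularity there is a good level $s\in[m/2,2m/3]$. Take $J$ from Lemma~\ref{returns}, of length $r=b^s$. Then
\[ Q(t)/r\to0,\qquad cr\to0,\qquad ct\to w\quad\text{with }0<|w|\le\kappa. \]
Dividing~\eqref{Q} by $t$ shows that $Q(t)/t\to\Im\bar w$. But $|t|\geq r$, so this limit is zero and $w$ is real. By~\eqref{shear}, $\ell$ converges to the dilation by $\theta=(1+w)^{-2}$.
\end{proof}

\begin{proposition}\label{cone}
There is $S_0\in\big\{\{0\},\,[0,\infty),\,(-\infty,0],\,\R\big\}$ such that $S(x_0)=S_0$ almost surely.
\end{proposition}

\begin{proof}
Call these four sets cones, and write $S=S(x_0)$. By~\eqref{birkhoff} and Poincar\'e recurrence, almost surely $S$ is a limit point of $b^nS$ both as $n\to+\infty$ and as $n\to-\infty$. Such a recurrent set has two properties.

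(a) \emph{If $S+\tau\subset S$ for some $\tau\ne0$, then $S$ is a cone.} Indeed, $b^{-n}S$ is mapped into itself by translation by $b^{-n}\tau$. In the limit, $S$ is mapped into itself by all translations of the sign of $\tau$. So $S$ is $\R$ or a half-line, and by recurrence the endpoint of a half-line must be $0$.

(b) \emph{If $\theta S\subset S$ for values $\theta\ne1$ arbitrarily close to $1$, then $S$ is a cone.} Taking powers and limits, we get $\theta S\subset S$ for all $\theta\ge1$ or for all $0<\theta\le1$. So $\theta S$ is monotone in $\theta$, and by recurrence it is constant.

By ergodicity, it suffices to rule out that $S$ is almost surely not a cone. In that case, by (b), the infimum of $|\log\theta|$ over the positive $\theta\neq1$ with $\theta S\subset S$ is almost surely positive, possibly infinite. It is unchanged when $S$ is replaced by $bS$, so it is almost surely constant. Fix $j\ge3$ such that $6b^{-j}$ is less than this constant. By (a) and Lusin's theorem, we can choose $K$ in \S\ref{good} so that $(x,E)\mapsto S(x)$ is continuous on $K$, and so that for every $(x,E)\in K$,
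\begin{equation}\label{nosym}
S(x)+\tau\not\subset S(x)\ \text{ if }\tau\neq0,\qquad \theta S(x)\not\subset S(x)\ \text{ if }0<|\log\theta|\le6b^{-j}.
\end{equation}

Lemma~\ref{pairs} provides data with $S(x'_k)=S(x_0(\omega_k))$, together with good levels $m_k$ such that $|c_k|b^{m_k}\to\kappa\in(0,2b^{-j}]$. If $m_k\le5n_k/4$ infinitely often, Lemma~\ref{dilation} applies. Otherwise $n_k<\infty$ and $|c_k|b^{6n_k/5}\le b^{-n_k/20}\to0$, so Lemma~\ref{translation} applies. Either way the data produce an element $\ell$ at some $(\bar x,\bar E)\in K$.

Since $|J_k|=|J_k'|$, equation~\eqref{scaling} gives
\[ S(x_0(\omega_k)\phi_{J_k})=S(x'_k\phi_{J'_k}). \]
The left side converges to $S(\bar x)$, by continuity on $K$. Upper semicontinuity, applied to the right side, yields $S(\bar x)\subset S(\bar x\ell^{-1})$. If $\ell=v_\tau$, this says that $S(\bar x)-\tau\subset S(\bar x)$. If $\ell$ is the dilation by $\theta$, it says that $\theta^{-1}S(\bar x)\subset S(\bar x)$. Both contradict~\eqref{nosym}.
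\end{proof}

\section{From Entropy to Density}\label{density}

It remains to show that the cone $S_0$ is non-trivial and points towards the limit set. The last step of the proof deals with supporting planes of the convex hull, which also need separate treatment in~\cite[\S6]{MMO2}.

\begin{proof}[Proof of Theorem~\ref{technical}]
Choose $K$ in \S\ref{good} so that $S=S_0$ on $K$. Since regular paths have positive probability, we may fix a regular path $\omega$ whose state $y_0=(x,E)$ lies in any prescribed set of full measure. In particular we take $y_0\in Y_0$.

\medskip\noindent\textbf{Step 1: nearby planes.} Write $y_0=\lim y_*\phi_{J_k}$ as in the definition of $Y_0$, and $x=x_*\phi_{J_k}\tilde f_k$ with $\tilde f_k\to e$. We claim that $\tilde f_k\notin H$ for large $k$. Otherwise, along a subsequence, the elements $g_*\phi_{J_k}\tilde f_k$ all lie in $g_*H$ and represent the same frame. They then lie in a single $\G^C$-orbit. But their base points $g_*\phi_{J_k}\tilde f_k\,o$ accumulate on $g_*F$, which is disjoint from $\L(\G^C)$. This proves the claim.

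The elements~\eqref{coords} with $\beta,c\in i\R$ and $|\lambda|=1$ form a transversal $\Sigma$ to $H$ at $e$. Write $\tilde f_k=h_kf_k$ with $h_k\in H$ and $f_k\in\Sigma\setminus\{e\}$, both tending to $e$. Put $(x_k',E_k')=y_*\phi_{J_k}h_k$. Then
\begin{equation}\label{approx}
x=x'_kf_k,\qquad E_k'\to E,\qquad f_k^{-1}E_k'\subset\L_x.
\end{equation}

\medskip\noindent\textbf{Step 2: $S_0\neq\{0\}$.} For $f\in\Sigma$, formula~\eqref{Q} becomes
\[ Q(t)=\Im\beta+t\Im\lambda+t^2\big(|c|^2\Im\beta-\Re\lambda\,\Im c\big), \]
so $|q_2|\ge|c|/2$ near $e$. If $Q_k$ is constant for some large $k$, then $f_k=v_\tau$ with $\tau\ne0$, and $-\tau\in S(x)=S_0$. Otherwise $n_k<\infty$ and $|c_k|b^{2n_k}\le2$. Lemma~\ref{translation}, with $\omega_k=\omega$, then gives $(\bar x,\bar E)\in K$ and $\tau\ne0$ with $\bar xv_{-\tau}\in X$. Again $-\tau\in S_0$.

Thus $S_0$ contains a half-line. We assume that $[0,\infty)\subset S_0$, the other case being symmetric. If $\L_{x_0}$ meets the open upper half-plane with positive probability, Proposition~\ref{sweep} shows that $\overline{\G C}$ contains a circle with dense orbit, and we are done. The same holds if $S_0=\R$. We may therefore assume that
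\begin{equation}\label{support}
\L_{x_0}\subset\{\Im z\le0\}\cup\{\infty\}\quad\text{almost surely,}
\end{equation}
and it suffices to find a negative number in $S_0$.

\medskip\noindent\textbf{Step 3: supporting planes.} By Lemma~\ref{nu}, the set $E_0\subset\L_{x_0}\cap\Rh$ is almost surely infinite. With~\eqref{support}, this means that the plane of $x_0$ contains a two-dimensional face of $\hull(\L)$. There are only countably many such faces. So $x_0$ lies almost surely in a countable union of sets of the form $x^\circ B$ with $B\subset H$ compact.

By Poincar\'e recurrence, almost surely $x_nh'_n=x_0$ for infinitely many $n>0$ and a bounded sequence $h'_n\in H$. The elements $\phi_{d_0}\cdots\phi_{d_{n-1}}h'_n$ then lie in the Fuchsian group $\{h\in H:x_0h=x_0\}$, and they move $o$ to points converging to $\eta$. We may thus assume that $\omega$ was chosen so that~\eqref{support} holds for $x$, and so that $\nu_{y_0}$ is non-atomic and carried by $E\cap\L(\Delta)$, where $\Delta=\{h\in H:xh=x\}$. In particular, $\Delta$ is non-elementary.

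Let $\epsilon_k=|\beta_k|+|\lambda_k-1|+|c_k|$. Along a subsequence $Q_k/\epsilon_k\to Q_\infty\neq0$, and on bounded sets
\begin{equation}\label{firstorder}
f_k^{\pm1}(z)=z\pm i\epsilon_kQ_\infty(z)+o(\epsilon_k).
\end{equation}
By~\eqref{approx} and~\eqref{support}, $Q_\infty\ge0$ on $E\cap\R$. As $Q_\infty$ has at most two roots, it is positive at some point of $\L(\Delta)\cap[0,1]$. Every orbit of a non-elementary group accumulates at every limit point, so there is $\gamma\in\Delta$ with $\gamma(\infty)\in\R$ and $Q_\infty(\gamma(\infty))>0$.

Now $x=x\gamma=(x'_k\gamma)(\gamma^{-1}f_k\gamma)$. The elements $\gamma^{-1}f_k\gamma$ satisfy~\eqref{firstorder} with $Q_\infty$ replaced by the polynomial $(Q_\infty\circ\gamma)/\gamma'$, whose coefficient of $t^2$ is positive. Decompose them along $H\Sigma$ as in Step 1. The $H$-components are within $o(\epsilon_k)$ of $e$, so the $\Sigma$-components have the same first order term. We obtain new data $x=x_k'f_k$ with $x_k'\in X$ and $f_k\in\Sigma$, for which $Q_k/\epsilon_k$ converges to a quadratic with positive leading coefficient. In particular $Q_k(t_k)>0$ for large $k$ whenever $|t_k|\to\infty$. Applying Lemma~\ref{translation} as in Step 2, we get $-\tau\in S_0$ with $\tau>0$.
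\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
The set $\L_{\mathrm b}$ is the union over integers $R$ of the compact sets $\L_R$ of endpoints of rays from $o$ which stay within distance $R$ of $\G o$. If the conclusion fails, some compact subset of $(C\cap\L_R)\setminus\L(\G^C)$ has positive Hausdorff dimension. We may take it to be $g_*F$ with $F\subset[0,1)$. The frames $x_*\phi_J$, for $J\subset[0,1)$ meeting $F$, stay in a compact set. Hence $F$ is tight, and $\G C$ is dense by Theorem~\ref{technical}.
\end{proof}

\section{Non-dense Circles in the Cusps}\label{cusps}

In this section $\G$ is Zariski dense and geometrically finite, and $\G C$ is not dense. Passing to a finite index subgroup changes neither $\L$ nor $\L(\G^C)$, so by Selberg's lemma we may assume that $\G$ is torsion-free.

\subsection{Cusp Coordinates}

We use the following standard facts~\cite{Bowditch}. There is a $\G$-invariant family of disjoint horoballs, one at each parabolic fixed point, which falls into finitely many orbits. The points of $\H^3$ which are within a given distance of $\hull(\L)$, and at most a given depth inside these horoballs, project to a compact subset of $M$.

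A \textbf{cusp coordinate} is a M\"obius coordinate $w$ in which one of the horoballs is the region of height greater than $1$. There is a constant $B_0$ such that in every cusp coordinate one of the following holds.
\begin{itemize}
\item \emph{Rank $2$.} The stabilizer of $\infty$ is a lattice of translations, and every point of $\C$ is within $B_0$ of $\L$.
\item \emph{Rank $1$.} The stabilizer of $\infty$ is generated by $w\mapsto w+\sigma$ with $|\sigma|\le B_0$, and $\L\cap\C$ lies in a strip of width $B_0$ parallel to $\sigma$.
\end{itemize}

The first lemma says that a horocycle in a supporting plane cannot escape through a cusp.

\begin{lemma}\label{horocycle}
There is a compact set $M_0\subset M$ with the following property. Take any coordinate in which $0,\infty\in\L\subset\{\Im z\le0\}\cup\{\infty\}$, and in which $(0,1)$ is not in a horoball of the family based at $\infty$. Then $(t,1)$ projects into $M_0$ for some $t\in\R$.
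\end{lemma}

\begin{proof}
The point $(0,1)$ lies in $\hull(\L)$. We may take $t=0$ unless it lies deep inside a horoball of the family, with base point $p\in\C$ and Euclidean diameter $T$. In that case $T$ is large and $|p|^2+1\le T$.

The map $w=T/(z-p)$ is a cusp coordinate. It sends the upper half-plane to a half-plane or to a disk of diameter $T/|\Im p|\ge\sqrt T$, free of limit points. So the cusp has rank $1$. Put $u=T/\sigma$. The orbit of the limit point $z=\infty$ under the stabilizer of $p$ contains the points
\[ \zeta_j=p+u/j\in\L,\qquad j\in\Z\setminus\{0\}. \]
Taking $j=\pm1$ gives $|\Im u|\le|\Im p|$.

We claim that $|\Im p|\le2B_0$, and may assume that $p\ne0$. The limit points $z=\infty$ and $z=0$ have $w=0$ and $w=-T/p$, so $|\Im(u/p)|\le B_0/|\sigma|$. Hence
\[ |\sin\arg p|\le|\sin\arg u|+|\sin\arg(u/p)|\le\frac{|\sigma||p|}{T}+\frac{B_0|p|}{T}. \]
Since $|p|^2\le T$, the claim follows. Consequently $|\Im\zeta_j|\le4B_0$ for all $j$.

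Take $j=\lceil\sqrt T/|\sigma|\rceil$, so that $\sqrt T/2\le|\zeta_j-p|\le\sqrt T$. The point $(\zeta_j,1)$ lies in $\hull(\L)$, and its height in the cusp coordinate is $T/(|\zeta_j-p|^2+1)\in[1/2,4]$. So it projects into a fixed compact set. It is within distance $4B_0$ of $(\Re\zeta_j,1)$, and we take $t=\Re\zeta_j$.
\end{proof}

\begin{lemma}\label{twoclusters}
There is a constant $B_1$ such that, in every cusp coordinate, each $D\in\overline{\G C}$ satisfies one of the following: $D$ is a line preserved by a non-trivial translation in $\G$, or $D\cap\L\cap\C$ is covered by two disks of radius $B_1$.
\end{lemma}

\begin{proof}
Suppose not. Then, in one fixed cusp coordinate, there are $D_k\in\overline{\G C}$, none preserved by a non-trivial translation in $\G$, each containing three points of $\L\cap\C$ whose mutual distances tend to infinity. We will show that $\overline{\G C}$ contains all the lines of some direction in some coordinate. This contradicts Proposition~\ref{sweep}.

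\medskip\noindent\textbf{Case 1: rank $2$.} It suffices to find one line in $\overline{\G C}$ whose direction is irrational for the lattice, since its translates are dense among its parallels. If some $D_k$ is a line, it is such a line. Otherwise the radii tend to infinity. Fix an irrational direction, translate a point of $D_k$ with that tangent direction into a fundamental domain, and pass to a limit.

\medskip\noindent\textbf{Case 2: rank $1$.} We arrange that $\sigma>0$ and that the smallest strip containing $\L\cap\C$ is $\{-W\le\Im w\le0\}$. Both of its boundary lines meet $\L\cap\C$. If infinitely many $D_k$ are lines, their slopes are non-zero and tend to $0$, so their translates accumulate on every horizontal line.

So let $D_k$ be a circle with center $\alpha+i\chi$ and radius $R$; we drop the index $k$. Two of the three points lie on the same side of the vertical diameter, at distances $u_1>u_2$ from it, and $u_1-u_2\to\infty$. From the equation of the circle,
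\[ (u_1-u_2)u_1\le u_1^2-u_2^2\le2W(|\chi|+W). \]
Hence $|\chi|\to\infty$ and $u_1/|\chi|\to0$. After a half-turn and a translation of the coordinate if necessary, we have $\chi\to+\infty$ and $0\in\L$.

The circle cuts the real axis in a chord of half-length $L=\sqrt{R^2-\chi^2}$, where $u_1^2\le L^2\le u_1^2+2W\chi+W^2$. So $L\to\infty$ and $\theta:=L/\chi\to0$. Over $[\alpha+L/2,\alpha+2L]$, the lower arc of $D_k$ is the graph of a function $\psi$ with
\[ \psi(\alpha+L)=0,\qquad \theta/3\le\psi'\le3\theta. \]
Put $r=\theta\min\{L,1/\theta\}^{1/2}$. Then $r\to0$, $\theta/r\to0$ and $r/(\theta L)\to0$.

Apply Lemma~\ref{horocycle} in the coordinate $w/r$. It gives a real $t$ such that $(t,r)$ projects into $M_0$. Along a subsequence, the frames $\G\phi_{[t,t+r]}$ converge to a frame $x$.

Let $\tau\in\R$. For large $k$ there is $u=\alpha+L+o(L)$ with $\psi(u)=\tau r$. Translate $D_k$ by a multiple of $\sigma$ which brings $u$ within $\sigma$ of $t$. Seen from $\G\phi_{[t,t+r]}$, the translate contains a graph of slope $O(\theta)$ over a longer and longer interval about $0$, with value $\tau+O(\theta/r)$ at $0$. It therefore converges to the line $\Im z=\tau$. So every horizontal line seen from $x$, suitably oriented, belongs to $\overline{\G C}$.
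\end{proof}

\subsection{Proof of Theorem~\ref{main}}

By Theorem~\ref{technical}, it suffices to show that every compact $F\subset[0,1)$ with $g_*F\subset\L\setminus\L(\G^C)$ is tight. The statement about Hausdorff dimension then follows, since $(C\cap\L)\setminus\L(\G^C)$ is $\sigma$-compact.

If $F$ is not tight, then for some $b$ there are $b$-adic intervals $J_k$, each with at least seven children meeting $F$, such that $x_*\phi_{J_k}$ leaves every compact set. Then $|J_k|\to0$, and we may assume that the base points $q_k=g_*\phi_{J_k}o$ converge to some $\xi\in g_*F$. They stay within bounded distance of rays from $g_*o$ to limit points, and hence of $\hull(\L)$. So $q_k$ lies in a horoball of the family, based at a point $p_k$, and its height $T_k$ in the corresponding cusp coordinate tends to infinity.

Along a subsequence, these horoballs are either all equal or have diameters tending to zero in the ball model. In both cases $p_k\to\xi$. Hence $p_k\notin\L(\G^C)$ for large $k$, and the first alternative of Lemma~\ref{twoclusters} fails for $C$. Thus $C\cap\L$ is covered by $\{p_k\}$ and two disks of radius $B_1$ in the cusp coordinate. These have visual diameter $O(B_1/T_k)$ from $q_k$. In other words, $F\cap J_k$ is covered by three sets of diameter $o(|J_k|)$. For large $k$ each of them meets at most two children of $J_k$, a contradiction.\qed

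\begin{proof}[Proof of Corollary~\ref{cor}]
If $\G C$ is not dense, Theorem~\ref{main} gives $\dimH\L(\G^C)>0$, so $\G^C$ is non-elementary. Such a circle contains three fixed points of hyperbolic elements of $\G$, so there are countably many of them. This proves (1). A separating circle with non-elementary stabilizer has a discrete or dense orbit~\cite[Corollary 3.6]{BO}, which gives (2).

For (3), a non-elementary subgroup of $\G^C\cap\mathrm{PSL}_2(\Z[i])$ is Zariski dense in $g_*Hg_*^{-1}$. So the Hermitian forms on $\C^2$ which it fixes are exactly the multiples of the form defining $C$. This line of forms is cut out by rational linear equations. Hence $C$ is defined by an integral form, and $\G C$ is closed.
\end{proof}

\section{Limit Points on Dense Circles}\label{converse}

This section proves Theorem~\ref{criterion}. By Bishop and Jones~\cite{BJ}, the limit set of a finitely generated Kleinian group is totally disconnected, is a circle, or has dimension greater than $1$. So $\delta>1$ and (3) implies (2). By Theorem~\ref{main}, (2) implies (1). We now assume (1) and prove (3).

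Let $\Delta=g_*^{-1}\G^Cg_*$. As $\Delta$ is finitely generated, $\Delta\backslash\H^2$ is the union of a compact set and finitely many cusps and flaring ends. Hence there is a compact set $A\subset\Rh\setminus\L(\Delta)$ with the following property. If a sequence in $\H^2$ diverges in the quotient and avoids a neighborhood of the cusps, then a subsequence can be moved by $\Delta$ so as to converge to an interior point of $A$. We show that $\dimA(\L\cap g_*A)\ge\alpha-1$ for every $1<\alpha<\delta$. Implied constants below do not depend on $r$.

Choose the coordinate so that $\L\cap\{|z|\le1\}$ has dimension $\delta$. For arbitrarily small $r$, this set contains at least $r^{-\alpha}$ points which are $3r$-separated. Since $\L$ is a continuum, the closed disk of radius $r$ about each of them contains a subcontinuum of $\L$ joining the center to the boundary. By Crofton's formula, a random line meeting $\{|z|\le2\}$ has points of a given subcontinuum on both of its sides with probability $\gg r$. So some line has this property for $\gg r^{1-\alpha}$ of the subcontinua. Every circle near that line also has it, and hence contains $\gg r^{1-\alpha}$ limit points in $\{|z|\le2\}$ which are $r$-separated.

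By density, infinitely many distinct circles $\gamma_kC$, $\gamma_k\in\G$, are of this kind. Write $\gamma_kg_*h_k=g_k$ with $h_k\in H$ and $g_k$ in a compact subset of $G$ independent of $r$. The points $h_ko$ diverge in $\Delta\backslash\H^2$, because the circles $\gamma_kC$ are distinct and $\G$ is discrete. They avoid a neighborhood of the cusps, because the frames $\G g_k$ stay in a compact set. So we may assume that $h_ko$ converges to an interior point of $A$.

Write $h_k=u_ka_ku_k'$, where $u_k,u_k'\in\mathrm{PSO}(2)$ and $a_k(t)=\rho_kt$ with $\rho_k\to0$. Then $u_k(0)$ converges to an interior point of $A$. The set
\[ \Rh\cap(g_*u_ka_k)^{-1}\L=\Rh\cap u_k'g_k^{-1}\L \]
contains $\gg r^{1-\alpha}$ points with spherical separation $\gg r$. All but $O(1)$ of them satisfy $|t|\le1/r$. So for some $1\le T\le2/r$, there are $\gg r^{1-\alpha}/\log(1/r)$ of them with $T\le1+|t|\le2T$, and their Euclidean separation is $\gg rT$.

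For large $k$, the map $g_*u_ka_k$ carries these points to a subset of $\L\cap g_*A$ of diameter $\ll\rho_kT$ and separation $\gg r\rho_kT$. Letting $r\to0$ gives $\dimA(\L\cap g_*A)\ge\alpha-1$.\qed

\section{Quasifuchsian Examples}\label{examples}

This section proves Theorem~\ref{example}, using groups generated by inversions in a necklace of disks.

\subsection{The Groups}

Put $\xi=\sqrt{2/3}$, and choose $\kappa_1,\dots,\kappa_4\in\{0,\xi\}$ with $\kappa_1=\xi$. Consider the four horizontal rows of points
\[ 10ki-\kappa_k+\Z,\qquad k=1,\dots,4, \]
within the strip $|\Re z|\le5$. Join their ends outside the strip so as to obtain the vertices of one simple closed polygon with unit sides, in which non-consecutive vertices are more than $2/\sqrt3$ apart. Place an open disk of radius $1/\sqrt3$ at each vertex. Consecutive disks meet with exterior angle $\pi/3$, and all other pairs have disjoint closures.

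Let $\Pi\subset\H^3$ be the region outside the half-balls over these disks. By Poincar\'e's polyhedron theorem, the group $W$ generated by the inversions is discrete, has fundamental polyhedron $\Pi$, and is isomorphic to the reflection group of a compact hyperbolic polygon with angles $\pi/3$. No two disks are tangent and no three meet. So $W$ is convex cocompact, and its limit set $\L$ lies in the union of the open disks. Each disk meets $\L$. Let $\G<W\cap G$ be a finite index subgroup isomorphic to the fundamental group of a closed orientable surface. Being convex cocompact, $\G$ is quasifuchsian.

Let $C$ be the imaginary axis. It separates $\L$, and it meets exactly one closed disk in each row. If $\kappa_k=0$, it meets that disk orthogonally.

\subsection{A Row with $\kappa_k=\xi$}

Translate so that the row lies in $\Z$ and $C=\{\Re z=\xi\}$. Let $B_\pm$ be the disks centered at $\pm1$, with inversions $r_\pm$. Then $C$ meets $B_+$. Since $1-\xi^2=1/3$, both inversions exchange $\xi$ and $-\xi$. Put
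\[ C_0=C,\quad C_1=r_+C_0,\quad C_2=r_-C_1,\quad C_3=r_+C_2,\quad\dots \]
For $n\ge1$, the circle $C_n$ has as a diameter the segment $[-\xi,t_n]$ if $n$ is odd and $[-t_n,\xi]$ if $n$ is even, where
\[ t_1=1,\qquad t_{n+1}=1-\frac1{3(1+t_n)}. \]
The sequence $t_n$ decreases strictly to $\xi$. So the $C_n$ are distinct and converge to $D=\{|z|=\xi\}$. For $n\ge1$ they lie in the annulus $\xi\le|z|\le1$, which meets no closed disk of the necklace other than $\overline B_\pm$.

Suppose that $\zeta\in C\cap\L\cap B_+$. Then $r_+\zeta$ is a limit point on $C_1$ outside $B_+$, so it lies in $B_-$. Continuing in this way, we find
\[ \zeta\in B_+\cap r_+B_-\cap r_+r_-B_+\cap\dots=\{\xi\}. \]
Conversely, $\xi$ is a fixed point of the hyperbolic element $r_+r_-$, so it is in $\L$. Such a row therefore contributes exactly one point to $C\cap\L$.

\subsection{Proof of Theorem~\ref{example}}

A power of $r_-r_+$ lies in $\G$, so distinct circles of $\G C$ converge to $D$. The circle $D$ separates $\L$, since one disk of the necklace lies inside it and others lie outside. By~\cite[Proposition 2.4]{MMO2}, $P\cap M^*$ is closed in $M^*$ only if $\G C$ has no accumulation point among the separating circles. So $P\cap M^*$ is not closed.

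Let $\mc F$ consist of $C$ and the circles $C_n$ from all the rows with $\kappa_k=\xi$, with orientations ignored. Whenever a member of $\mc F$ meets a closed disk of the necklace, its image under the corresponding inversion is again in $\mc F$. The plane $\hull(C)$ meets $\Pi$. Following it from one $W$-translate of $\Pi$ to the next, we see that its image in $W\backslash\H^3=\Pi$ lies in the union of the planes bounded by members of $\mc F$. The closure of $\mc F$ is compact and countable. Hence $P$ lies in a closed subset of $M$ of measure zero, and $P\cap M^*$ is not dense in $M^*$.

If every $\kappa_k$ equals $\xi$, then $|C\cap\L|=4$. If $\kappa_2=\kappa_3=\kappa_4=0$, then $C$ is preserved by the inversions in three disks with disjoint closures. The limit set of the group they generate is a uniformly perfect Cantor set contained in $C\cap\L$.\qed

\end{document}
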